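\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,cases}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{\bf Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Gradient estimates for oblique problems]{Sharp gradient estimates in periodic homogenization of elliptic equations with oblique boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study elliptic equations with $\ep$-periodic coefficients under oscillating oblique derivative and contact angle conditions. For the conormal condition, Kenig, Lin and Shen proved a Lipschitz estimate which is uniform in $\ep$, and Lin raised the problem of treating oblique conditions. We prove that this estimate holds in all half-spaces, with a constant independent of the normal, and on curved boundaries up to the scale $\sqrt\ep$. In every smooth bounded domain it fails at all larger scales, even for the Laplacian. The gradient is always $O(\ep^{-1/2+\delta})$ for some $\delta>0$, and the exponent $1/2$ is optimal in dimension three. For linear conditions, uniform $W^{1,p}$ bounds hold away from finitely many normal directions, and everywhere in uniformly convex planar domains.
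\end{abstract}

\maketitle

\section{Introduction}

This paper deals with estimates, uniform in the period $\ep>0$, for the problem
\begin{numcases}{}
u^\ep+L_\ep u^\ep=f & in $\Omega$, \label{eq:1}\\
B\Big(x,\frac x\ep,Du^\ep\Big)=0 & on $\partial\Omega$, \label{eq:2}
\end{numcases}
where $L_\ep:=-\dv(A(\frac x\ep)D\,\cdot)$. Here $n\ge2$, $\Omega\subset\R^n$ is a bounded domain with smooth boundary and outward unit normal $\nu$, and $f$ is Lipschitz. In local statements $\Omega$ may also be a half-space. Solutions are of class $C^2$ in the interior and $C^1$ up to the boundary. Our standing assumptions are that, for some $\Lambda\ge1$,
\begin{itemize}
\item[(A1)] $A\in C^\infty(\R^n,\R^{n\times n})$ is $\Z^n$-periodic and $A(y)\xi\cdot\xi\ge|\xi|^2/\Lambda$,
\item[(A2)] $B(x,y,p)$ is $\Z^n$-periodic in $y$, $|B(x,y,0)|\le\Lambda$, and
\[
|B(x,y,p)-B(x',y',q)|\le\Lambda|p-q|+\Lambda(1+|p|)(|x-x'|+|y-y'|),
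\]
\item[(A3)] $B(x,y,p+t\nu(x))-B(x,y,p)\ge t/\Lambda$ for $t\ge0$.
\end{itemize}
No convexity is required. The main examples are the \emph{oblique derivative condition} and the \emph{contact angle condition},
\[
B_{\rm N}(x,y,p):=\gamma(x,y)\cdot p-g(x,y),\qquad
B_{\rm C}(x,y,p):=\nu(x)\cdot p-\cos\theta(x,y)|p|.
\]
Here $\gamma,g,\theta$ are bounded, Lipschitz and periodic in $y$, $\inf\gamma\cdot\nu>0$, and $\theta$ stays in a compact subset of $(0,\pi)$.

Mitake and Ni \cite{MN} found the optimal rate of homogenization for first order convex Hamilton--Jacobi equations on perforated domains under these two conditions, with $\theta\ge\pi/2$. There, a uniform Lipschitz bound follows from coercivity. For elliptic equations such a bound is one of the main results of the theory. It was proved by Avellaneda and Lin \cite{AL} for the Dirichlet problem. Kenig, Lin and Shen \cite{KLS} proved it, together with $W^{1,p}$ and nontangential maximal function estimates, for the conormal problem $\gamma=A^T\nu$; see also \cite{AS,SZ}. As recalled in \cite{MN}, Lin \cite{L} singled out the case of a general nowhere tangential $\gamma$ as an open problem, already for the Laplacian.

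An oblique problem has no variational structure, and the work on it has concentrated on identifying the limit. Half-spaces with rational normals are treated in \cite{BDLS}, oscillating Neumann data in general domains in \cite{CK1}, and nonlinear oblique conditions in strips with arbitrary normals in \cite{CK2}. The classical gradient estimates \cite{LT,LZ} depend on the continuity of the coefficients, and are uniform in $\ep$ only on balls of radius $O(\ep)$.

We determine the exact range of scales on which the Lipschitz estimate of \cite{KLS} extends to oblique conditions. Our main result is the following.

\begin{thm}\label{thm:main}
Assume {\rm(A1)--(A3)}. Let $x_0\in\ol\Omega$, $0<r\le1$, and let $u$ solve
\begin{equation}\label{eq:loc}
L_\ep u=f\ \text{ in }\Omega\cap B_r(x_0),\qquad B\Big(x,\frac x\ep,Du\Big)=0\ \text{ on }\partial\Omega\cap B_r(x_0).
\end{equation}
If $\Omega$ is a half-space, or if $r\le\sqrt\ep$, then
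\begin{equation}\label{eq:lip}
|Du(x_0)|\le C\Big(1+\frac1r\osc_{\Omega\cap B_r(x_0)}u+r\|f\|_\infty+r\ep\|Df\|_\infty\Big).
\end{equation}
For half-spaces, $C$ depends only on $n$, $A$ and $\Lambda$. Otherwise it also depends on $\Omega$.
\end{thm}

No Diophantine condition is imposed on the normal, and no convexity on $\Omega$. We next turn to global bounds of the form
\begin{equation}\label{eq:glob}
|Du^\ep(x)|\le C\big(\dist(x,\partial\Omega)+\sqrt\ep\big)^{\sigma-1},
\end{equation}
with $C$ independent of $\ep$. Such a bound controls $Du^\ep$ in $L^p$ for $p<1/(1-\sigma)$.

\begin{thm}\label{thm:glob}
Assume {\rm(A1)--(A3)}, and let $u^\ep$ solve \eqref{eq:1}--\eqref{eq:2}.
\begin{enumerate}
\item[(i)] There is $\sigma>0$ such that \eqref{eq:glob} holds in $\Omega$.
\item[(ii)] Let $B=B_{\rm N}$ and $\sigma\in(0,1)$. There is $N$ such that \eqref{eq:glob} holds in a neighborhood of each boundary point whose normal is not parallel to any $k\in\Z^n$ with $0<|k|\le N$.
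\item[(iii)] Let $B=B_{\rm N}$ and $n=2$, and let the curvature of $\partial\Omega$ vanish nowhere. Then \eqref{eq:glob} holds in $\Omega$ for every $\sigma\in(0,1)$.
\end{enumerate}
\end{thm}

Neither the scale $\sqrt\ep$ nor the resulting exponent $1/2$ can be improved.

\begin{thm}\label{thm:sharp}
{\rm(i)} Let $\Omega\subset\R^n$ be any smooth bounded domain, $n\ge2$. There are smooth data of each of the two kinds
\begin{itemize}
\item[(a)] $A=I$, and $\gamma(x,y)$ arbitrarily close to $\nu(x)$,
\item[(b)] $\gamma=\nu$, and $A(y)$ symmetric and arbitrarily close to $I$,
\end{itemize}
with the following property. If $r_\ep\le1$ and $r_\ep/\sqrt\ep\to\infty$, then the solutions of
\[
r_\ep^{-2}u^\ep+L_\ep u^\ep=0\ \text{ in }\Omega,\qquad \gamma\Big(x,\frac x\ep\Big)\cdot Du^\ep=1\ \text{ on }\partial\Omega
\]
satisfy $\|u^\ep\|_\infty\le Cr_\ep$ and $\|Du^\ep\|_\infty\to\infty$. In particular, \eqref{eq:lip} fails for $r=r_\ep$.

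{\rm(ii)} There is a solid torus $\Omega\subset\R^3$ such that, for each $\delta\in(0,\frac12)$, one can find a smooth periodic $\gamma$ with $\gamma\cdot\nu=1$ for which the solutions of
\[
u^\ep-\Delta u^\ep=x_1\ \text{ in }\Omega,\qquad \gamma\Big(x,\frac x\ep\Big)\cdot Du^\ep=0\ \text{ on }\partial\Omega
\]
satisfy $\|u^\ep\|_{C^\delta(\partial\Omega)}\to\infty$, and $\|Du^\ep\|_\infty\ge\ep^{-1/2+\delta}$ for all small $\ep$.
\end{thm}

By (b), merely replacing the conormal with the normal destroys the estimate of \cite{KLS}. By (ii) and Morrey's inequality, in dimension three there is in general no uniform bound for $Du^\ep$ in $L^p(\Omega)$ for any given $p>3$, or in $L^p(\partial\Omega)$ for any given $p>2$. Thus none of the three estimates of \cite{KLS} extends in full.

The scale $\sqrt\ep$ arises as follows. At a boundary point with normal $k/|k|$, $k\in\Z^n$, the phase $k\cdot x/\ep$ is stationary along $\partial\Omega$. Beyond the distance $\sqrt\ep$ it oscillates, in a direction which depends on how the point is approached. The average of an oblique condition depends on this direction, so the effective condition is discontinuous. The reduction to two-dimensional problems near a rational normal goes back to \cite{CK1,FK}. In our examples these problems can be solved explicitly.

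The proof of Theorem \ref{thm:main} does not use an effective boundary condition. We apply a H\"older estimate to differences $u(\cdot+\ep z)-u$ with $z\in\Z^n$, an idea which is classical when the translations are exact symmetries; see \cite{MS} and \cite[Section 5.3]{CC}. Here $z$ is only almost tangent to the boundary, and the error is proportional to the very gradient we want to bound. The key point is that these errors have a sum of order almost $1/N$ once we discard a set of scales of total logarithmic length $\log N$. Crossing the discarded scales costs only a factor $N^{1-\alpha}$, so the errors can be absorbed. For divergence form equations with quasiperiodic coefficients, Lipschitz estimates without Diophantine conditions were recently obtained in \cite{NWXZ}.

We do not determine the exact growth of $\|Du^\ep\|_\infty$ in the plane, or its worst growth in convex domains of higher dimension.

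\medskip
\noindent\textbf{Notation.}
We write $L:=L_1$, and $\Pi_\nu$ for the orthogonal projection onto $\nu^\perp$. A dyadic number is one of $1,2,4,\dots$. Oscillations over a ball are taken over its intersection with the domain. Unless otherwise indicated, $C,c>0$ depend only on the data, and not on the choice of a half-space. We always take $\ep$ small, since for $\ep\ge c$ the estimates are classical.

\medskip
\noindent\textbf{Organization.}
Section \ref{sec:basic} contains barrier arguments and the H\"older estimate. In Section \ref{sec:ap} we construct almost periods of hyperplanes. Sections \ref{sec:main}, \ref{sec:glob} and \ref{sec:sharp} give the proofs of the three theorems.

\section{Basic properties of solutions}\label{sec:basic}

We use the following known results.
\begin{itemize}
\item[(K1)] (\cite{LT,Li}) For bounded $\Omega$ and $c>0$, the equation $cu+L_\ep u=f$ with \eqref{eq:2} has a unique solution. There is $\alpha\in(0,1)$ such that, if $u$ solves \eqref{eq:loc} with $r\le\ep$, then $\|Du\|_\infty+r^\alpha[Du]_{C^\alpha}$ on $\Omega\cap B_{r/2}(x_0)$ is bounded by the right-hand side of \eqref{eq:lip}.
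\item[(K2)] The interior Harnack inequality and H\"older estimate for $L_\ep$ are uniform in $\ep$ (\cite[Chapter 8]{GT}). So is the interior estimate $|Du(x)|\le C(r^{-1}\osc_{B_r(x)}u+r\|L_\ep u\|_{L^\infty(B_r(x))})$ (\cite{AL}).
\end{itemize}
Let $L_0=-\dv(\ol AD\,\cdot)$ be the homogenized operator, and let $\chi_i,\chi_{ij}$ be the smooth periodic correctors of first and second order (\cite{BLP}). Then
\[
E_\ep\varphi:=\varphi+\ep\chi_i\Big(\frac x\ep\Big)\partial_i\varphi+\ep^2\chi_{ij}\Big(\frac x\ep\Big)\partial_{ij}\varphi
\]
satisfies
\begin{equation}\label{eq:exp}
|L_\ep E_\ep\varphi-L_0\varphi|\le C\big(\ep|D^3\varphi|+\ep^2|D^4\varphi|\big).
\end{equation}
In particular, $P_p:=E_1(p\cdot y)$ solves $LP_p=0$. By (A2) and (A3), with $\nu=\nu(x)$,
\begin{equation}\label{eq:obl}
|(p-q)\cdot\nu|\le\Lambda^2|\Pi_\nu(p-q)|+\Lambda|B(x,y,p)-B(x,y,q)|.
\end{equation}

We often pass to \emph{cell variables}, that is, we replace $\Omega$ by $\cD:=\Omega/\ep$ and $u$ by $u(\ep y)/\ep$. We may move the origin, since this only translates the coefficients. Suppose that $0\in\partial\cD$, and write $\nu_0:=\nu(0)$ and $y':=\Pi_{\nu_0}y$. We say that $\cD$ is \emph{flat} in $B_R$ if it is given there by $d>0$, where
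\begin{equation}\label{eq:flat}
d(y):=\phi(y')-y\cdot\nu_0,\qquad \phi(0)=0,\quad D\phi(0)=0,\quad |D^2\phi|\le R^{-2}.
\end{equation}
This holds for $R\le c\ep^{-1/2}$, and for all $R$ in a half-space.

\begin{lem}\label{lem:contact}
There are $c_0,R_0>0$ with the following property. Let $\cD$ be a smooth domain with $0\in\partial\cD$, let $R\ge R_0$, and assume that $y\cdot\nu_0\le c_0R$ in $\cD\cap B_R$. Let $\lambda>0$, and suppose that
\[
Lw\le\lambda/R\quad\text{and}\quad w\le w(0)+\lambda R\qquad\text{in }\cD\cap B_R.
\]
Then $|Dw(y)-a\nu(y)|\le C\lambda$ for some $y\in\partial\cD\cap B_R$ and $a\ge0$.
\end{lem}

\begin{proof}
Put $s:=-y\cdot\nu_0$ and $q:=(|y|^2+C_0s(2R-s))/R$, with $C_0\ge1$ so large that $L_0q\ge1/R$. If $c_0=1/(12C_0)$, then $q\ge3R/4$ on $\ol\cD\cap\partial B_R$. In $B_R$ we have $LE_1q=L_0q$ and $|E_1q-q|+|DE_1q|\le C$. Thus $w-2\lambda E_1q$ is a strict subsolution, and for large $R$ it is smaller on $\partial B_R$ than at $0$. Its maximum is therefore attained on $\partial\cD\cap B_R$, where its gradient is a nonnegative multiple of $\nu$.
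\end{proof}

\begin{lem}\label{lem:W}
There is $d_0\in(0,1)$ such that, if $\cD$ is flat in $B_{2R}$ and $R\ge C$, then there is $W>0$ with $LW=0$ and $|W-d|\le C$ in $\cD\cap B_{2R}$, and
\[
cd\le W\le Cd,\qquad c\le|DW|\le C\qquad\text{in }\{0\le d\le d_0\}\cap B_R.
\]
\end{lem}

\begin{proof}
Solve $LW=0$ in $\cD\cap B_{2R}$ with boundary values $d$. Comparison with $-P_{\nu_0}\pm C$ gives $|W-d|\le C$. Hence $W\ge1$ at a fixed depth, and $W$ is bounded in $C^{1,1/2}$ near $\partial\cD\cap B_{3R/2}$. The Harnack inequality and the Hopf lemma at unit scale give $-\partial_\nu W\ge c$ there, and the assertions follow.
\end{proof}

\begin{lem}\label{lem:touch}
There are $K,R_1\ge1$ with the following property. Let $x\in\partial\Omega$ and $F,G\ge0$. Assume that, within $B_{R_1\ep}(x)$, we have $L_\ep u\le F$ in $\Omega$ and $\partial_\nu u\le\Lambda^2|\Pi_\nu Du|+G$ on $\partial\Omega$. If the maximum of $u-E_\ep\varphi$ over $\ol\Omega\cap B_{R_1\ep}(x)$ is attained at $x$, then
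\[
\partial_\nu\varphi(x)\le K\big(|\Pi_\nu D\varphi(x)|+G+\ep F+\ep\|D^2\varphi\|_\infty\big).
\]
\end{lem}

\begin{proof}
Use cell variables centered at $x$, and write $p:=D\varphi(x)=b\nu_0+p'$. We may assume $b>0$. By Taylor's formula, $w:=u-P_{p'}+bW$ satisfies the assumptions of Lemma \ref{lem:contact} with $R=R_1$ and
\[
\lambda=C|p|/R_1+CR_1\ep(F+\|D^2\varphi\|_\infty).
\]
At the resulting boundary point, $Du=(a+b|DW|)\nu+O(|p'|+\lambda)$. The boundary inequality gives $cb\le C(|p'|+\lambda)+G$. For large $R_1$ the term $Cb/R_1$ is absorbed.
\end{proof}

The next proof adapts the barrier argument of \cite{LT}. We decrease $\alpha$ so that the same exponent serves here and in (K1).

\begin{prop}[H\"older estimate]\label{prop:hol}
Let $x_0\in\ol\Omega$ and $\ep\le\rho\le r\le1$. Assume that, within $B_r(x_0)$, we have $|L_\ep u|\le F$ in $\Omega$ and $|\partial_\nu u|\le\Lambda^2|\Pi_\nu Du|+G$ on $\partial\Omega$. Then
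\[
\osc_{B_\rho(x_0)}u\le C\Big(\frac\rho r\Big)^\alpha\Big(\osc_{B_r(x_0)}u+rG+r^2F\Big).
\]
\end{prop}

\begin{proof}
By (K2) we may assume $x_0=0\in\partial\Omega$. Let $d$ here denote the distance to the boundary. After rescaling, the usual iteration reduces the assertion to the following one. If $r=1$, $0\le u\le1$, $u(-\nu(0)/4)\ge1/2$, and $\ep$, $F$, $G$, $|D^2d|$ are small, then $u\ge c$ in a ball $B_\eta$ of fixed radius.

Set $\varphi:=d+d^2+\kappa(\frac18-|x|^2)$. Fix $\kappa>0$ so small that $L_0\varphi\le-c$ and $1-\kappa>2K\kappa$, and let $\eta:=\kappa/64$. The Harnack inequality gives $u\ge c_1$ on $\{d\ge\eta/2\}\cap B_{3/4}$. Consider $c_1E_\ep\varphi-u$ on $\{d\le\eta\}\cap B_{3/4}$. It is negative where $d\ge\eta/2$ or $|x|\ge1/2$, and it has no interior maximum by \eqref{eq:exp}. On $\partial\Omega\cap B_{1/2}$ we have $-\partial_\nu\varphi\ge1-\kappa$ and $|\Pi_\nu D\varphi|\le\kappa$. Thus Lemma \ref{lem:touch}, applied to $-u$ and $-c_1\varphi$, excludes a maximum there. Hence $u\ge c_1E_\ep\varphi\ge c$ in $B_\eta$.
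\end{proof}

\begin{lem}\label{lem:sup}
Let $\Omega$ be bounded and $\sqrt\ep\le r\le1$. If $r^{-2}u+L_\ep u=f$ in $\Omega$ and \eqref{eq:2} holds, then $\|u\|_\infty\le C(r+r^2\|f\|_\infty)$.
\end{lem}

\begin{proof}
Let $d\ge0$ be smooth and equal to the distance function near $\partial\Omega$. Set
\[
\varphi:=\lambda r(C_1+e^{-d/r}),\qquad \lambda:=C_2\big(1+r\|f\|_\infty+\ep r^{-2}\|u\|_\infty\big).
\]
For large $C_1$ we have $(r^{-2}+L_\ep)E_\ep\varphi\ge\lambda/r>|f|$. On $\partial\Omega$ we have $D\varphi=\lambda\nu$. For large $C_2$, \eqref{eq:obl} and Lemma \ref{lem:touch} therefore show that $\pm u-E_\ep\varphi$ has no positive maximum. Thus $\|u\|_\infty\le C\lambda r$, and the term $C\ep r^{-1}\|u\|_\infty$ is absorbed.
\end{proof}

\section{Almost periods of hyperplanes}\label{sec:ap}

Fix a unit vector $\nu$. For $N\ge1$, define
\[
\omega_N=\omega_N(\nu):=\min\{|\Pi_\nu k|\mid k\in\Z^n,\ 0<|k|\le N\}\in[0,1].
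\]
The constants in this section depend only on $n$ and $\alpha$.

\begin{defn}
A number $t\ge1$ is $(\ell,h)$-admissible if, for each $v\perp\nu$ with $|v|\le t$, there is $z\in\Z^n$ with $|v-\Pi_\nu z|\le\ell$ and $|z\cdot\nu|\le h$.
\end{defn}

\begin{lem}\label{lem:lat}
{\rm(i)} If $\omega_N>0$, then for each $v\in\R^n$ there is $z\in\Z^n$ with $|v-z|\le C/\omega_N$ and $|(v-z)\cdot\nu|\le C/N$. In particular, every $t$ is $(C/\omega_N,C/N)$-admissible.

{\rm(ii)} If $k\in\Z^n\setminus\{0\}$ and $\omega:=|\Pi_\nu k|\le|k|/2$, then every $t\ge|k|$ is $(C|k|,Ct\omega/|k|)$-admissible.
\end{lem}

\begin{proof}
(i) Let $S:=\omega_N\Pi_\nu+N\nu\otimes\nu$. Considering $|k|\le N$ and $|k|>N$ separately, we see that $|S^{-1}k|\ge1$ for all $k\in\Z^n\setminus\{0\}$. By the transference theorem \cite{Ba}, the covering radius of a lattice times the length of the shortest nonzero vector of its dual is at most $C$. Thus $|S(v-z)|\le C$ for some $z\in\Z^n$.

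(ii) We may assume $k_n\ne0$. The integer vectors $k_ne_i-k_ie_n$, $i<n$, span $k^\perp$ and have length at most $|k|$. Each $v\perp\nu$ equals $\Pi_\nu\tilde v$ for some $\tilde v\perp k$ with $|\tilde v|\le2|v|$. Choose $z\in\Z^n\cap k^\perp$ with $|z-\tilde v|\le n|k|$. Then $|z\cdot\nu|\le|z|\omega/|k|\le Ct\omega/|k|$.
\end{proof}

\begin{prop}\label{prop:scales}
Let $N$ be large. There is a set $\cE$, which is the union of at most two intervals $[a_i,b_i]$ with $\prod_i(b_i/a_i)\le N$, such that each dyadic $t\notin\cE$ is $(\ell_t,h_t)$-admissible, where $1\le\ell_t\le Ct$ and $h_t\le C/N$. Moreover, there are numbers $K_t\ge1$ with
\begin{equation}\label{eq:sums}
\sum_{t\notin\cE}\Big(K_t^{-\alpha}+\Big(\frac{\ell_t}t\Big)^\alpha\Big)\le C,\qquad
\sum_{t\notin\cE}h_tK_t^{1-\alpha}\le CN^{-1+\alpha/2}.
\end{equation}
\end{prop}

\begin{proof}
Let $k$ attain $\omega:=\omega_N$, and set
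\[
\cE:=[1,|k|]\cup\Big[\frac{|k|}{N\omega},\frac1\omega\Big],
\]
omitting the second interval if $\omega=0$. Whenever $h_t=0$ below, we take $K_t:=t$.

Suppose first that $|k|<t<|k|/(N\omega)$. Then $\omega<1/N$, and Lemma \ref{lem:lat} (ii) gives $\ell_t=C|k|$ and $h_t=Ct\omega/|k|$. If $\omega>0$, put $K_t:=|k|/(N\omega t)$, so that $h_tK_t^{1-\alpha}=CK_t^{-\alpha}/N$. The sums over these $t$ are geometric and satisfy \eqref{eq:sums}.

It remains to treat $t>1/\omega$. Put $N_j:=2^jN$ and $t_j:=2^{j/2}/\omega_{N_j}\in[1,\infty]$ for $j\ge0$, and consider $t\in[t_j,t_{j+1})$.

Case 1. $\omega_{N_{j+1}}=\omega_{N_j}$, or $t\le N_{j+1}^2$. There are at most $C\log N_j$ such dyadic $t$. By Lemma \ref{lem:lat} (i), we can take
\[
\ell_t=C/\omega_{N_j}=C2^{-j/2}t_j,\qquad h_t=C/N_j.
\]

Case 2. $\omega_{N_{j+1}}<\omega_{N_j}$ and $t>N_{j+1}^2$. A vector attaining $\omega_{N_{j+1}}$ then has length in $(N_j,N_{j+1}]$. By Lemma \ref{lem:lat} (ii), we can take
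\[
\ell_t=CN_{j+1}\le C\sqrt t,\qquad h_t=\frac{Ct\omega_{N_{j+1}}}{N_j}\le\frac{C2^{-j/2}}N\,\frac t{t_{j+1}}.
\]

Summing over $t$ and then over $j$, we get $\sum(\ell_t/t)^\alpha\le C$, and $\sum h_t^\beta\le C_\beta N^{-\beta}\log N$ for each $\beta>0$. The choice $K_t:=h_t^{-\alpha/4}$ now gives \eqref{eq:sums}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

The theorem will follow from an estimate in which a fraction of the gradient is allowed on the right-hand side.

\begin{prop}\label{prop:int}
There is $\eta\in(0,\frac12)$ with the following property. Let $r\le\eta$ if $\Omega$ is a half-space, and $r\le\eta\sqrt\ep$ otherwise. Let $u$ solve \eqref{eq:loc} with $r(\|f\|_\infty+\ep\|Df\|_\infty)\le1$, and set
\[
M:=1+\|Du\|_\infty,\qquad m_0:=1+r^{-1}\osc_{B_r(x_0)}u.
\]
Then $|Du(x_0)|\le M/4+Cm_0$.
\end{prop}

We shall fix large constants $T$, $J$, $N$, in this order, and then $\eta$. If $r\le C\ep$, the assertion follows from (K1). Otherwise let $R$ be the dyadic number with $R\le r/(100J\ep)<2R$, which we may assume to be large. By (K2) we may also assume $\dist(x_0,\partial\Omega)\le\ep R/4$.

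We use cell variables centered at the boundary point nearest to $x_0$. Then $u$ is defined in $\cD\cap B_{50JR}$. For small $\eta$ the domain is flat there, and
\begin{equation}\label{eq:small}
R|D\phi|+R^2|D^2\phi|+\ep R\le C\eta,\qquad |Lu|+|D(Lu)|\le1/R.
\end{equation}
By (K1), $Du$ is bounded by $CM$ in $C^\alpha$ on unit balls. The interior Schauder estimate, applied to $u$ minus an affine function, then gives
\begin{equation}\label{eq:hess}
|D^2u|\le CMd^{\alpha-1}\quad\text{in }\{0<d\le2\}\cap B_{10JR}.
\end{equation}

For $v\perp\nu_0$, let
\[
X_vy:=y+v+\big(\phi(y'+v)-\phi(y')\big)\nu_0.
\]
This map preserves $d$, and $X_v\circ X_v=X_{2v}$. Put $s(t):=Jt^{3/4}R^{1/4}$, so that
\begin{equation}\label{eq:room}
s(2t)-s(t)\ge\tfrac12Jt(R/t)^{1/4}.
\end{equation}
For dyadic $t\le R$, define
\begin{align*}
\tau(t)&:=\sup\big\{t^{-1}|u(X_vy)-u(y)|\mid y\in\ol\cD,\ |y|\le s(t),\ v\perp\nu_0,\ |v|\le t\big\},\\
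\mu(t)&:=m_0+\sup\{\tau(\rho)\mid t\le\rho\le R\},\\
m(t)&:=m_0+\sup\big\{\rho^{-1}\osc_{B_\rho(y)}u\mid t\le\rho\le R,\ y\in\ol\cD,\ |y|\le s(\rho)\big\},
\end{align*}
where $\rho$ is dyadic. Clearly $\mu(t)\le Cm(t)$ and $m(R)\le Cm_0$. By Proposition \ref{prop:hol},
\begin{equation}\label{eq:cross}
m(t)\le C(\rho/t)^{1-\alpha}m(\rho)\quad\text{for }t\le\rho\le R.
\end{equation}

We first show that the tangential slopes control all slopes.

\begin{lem}\label{lem:normal}
If $T$ and $J$ are large, then $m(t)\le C\mu(t)$ for all dyadic $t\le R$.
\end{lem}

\begin{proof}
Let $t_0$ be a large constant. We claim that, for $t_0\le t\le R/2$ and $y_0\in\partial\cD$ with $|y_0|\le s(t)$,
\begin{equation}\label{eq:slab}
t^{-1}\osc_{B_t(y_0)}u\le C\big(1+\tau(2t)+m(2t)/T\big),
\end{equation}
where $C$ does not depend on $T$ or $J$.

Write $\varrho:=|y'-y_0'|$ and $y_1:=y_0-2t\nu_0$. By \eqref{eq:room}, the slab $\{0\le d\le2t,\ \varrho\le2Tt\}$ lies in $B_{s(2t)}$ if $J\ge CT$. On its bottom $\{d=2t\}$ we have $|u-u(y_1)|\le C\tau(2t)(t+\varrho)$. At any other point of the slab, the same bound holds with the additional term $2t\,m(2t)$. Thus, with $\lambda:=C(1+\tau(2t)+m(2t)/T)\ge1$,
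\[
|u-u(y_1)|\le\lambda(t+\varrho)\quad\text{where }d=2t\ \text{ or }\ \varrho\ge Tt.
\]
Set
\[
\psi:=3(t^2+\varrho^2)^{1/2}+C_1\big(10t-(t-y\cdot\nu_0)^2/t\big).
\]
Choose $C_1$ large, and then $t_0$ large. In the slab we then have $E_1\psi>t+\varrho$, $LE_1\psi>1/t$ and $|D^2\psi|\le1$. On $\partial\cD$ we have $\partial_\nu\psi\ge C_1$ and $|\Pi_\nu D\psi|\le4$. By \eqref{eq:small} and Lemma \ref{lem:touch}, the functions $\pm(u-u(y_1))-\lambda E_1\psi$ have no positive maximum in the slab. This proves \eqref{eq:slab}.

Now let $B_\rho(y)$ be a ball in the definition of $m(t)$. Let $y_0:=y+d(y)\nu_0\in\partial\cD$, and let $\rho'$ be the least dyadic number above $4(\rho+d(y)+t_0)$. If $\rho'\le R/2$, then $|y_0|\le s(\rho')$ and
\[
\rho^{-1}\osc_{B_\rho(y)}u\le C\Big(1+(\rho')^{-1}\osc_{B_{\rho'}(y_0)}u\Big).
\]
Indeed, this is trivial if $d(y)\le8\rho$, and follows from (K2) otherwise. If $\rho'>R/2$, the same argument bounds the left-hand side by $C(J)m_0$. Hence \eqref{eq:slab} gives $m(t)\le C(J)\mu(t)+Cm(t)/T$. We take $T=2C$.
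\end{proof}

The next lemma is the main step. On the scales outside $\cE$, the tangential slope changes by a summable amount.

\begin{lem}\label{lem:tan}
Let $\cE$ be given by Proposition {\rm\ref{prop:scales}} for $\nu_0$ and $N$. For dyadic $t\le R/2$ with $t\notin\cE$,
\[
\tau(t)\le\tau(2t)+a_t\,m(2t)+b_tM,
\]
where $a_t,b_t\ge0$, $\sum a_t\le C$ and $\sum b_t\le C(N^{-1+\alpha/2}+\eta)$. Here $C$ is independent of $N$ and $\eta$.
\end{lem}

\begin{proof}
Let $v\perp\nu_0$ with $|v|\le t$. Choose $z\in\Z^n$ with $|v-z'|\le\ell_t$ and $|z\cdot\nu_0|\le h_t$. Put
\[
e:=h_t+\eta t/R,\qquad q(y):=\phi(y'+z')-\phi(y')-z\cdot\nu_0.
\]
By \eqref{eq:small}, $\|q\|_{C^2}\le Ce$, and $Ce\le d_0/4$ for large $N$ and small $\eta$. Take a smooth cutoff $\zeta$ with $\zeta=1$ on $[0,d_0/2]$ and $\zeta=0$ on $[d_0,\infty)$, and define
\[
Sy:=y+z+\zeta(d(y))q(y)\nu_0.
\]
This map equals $X_{z'}$ near $\partial\cD$, and it is the lattice translation by $z$ where $d\ge d_0$. Also, $d(Sy)=d+(1-\zeta)q\ge d/2$.

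The map $Sy-y-z$ has $C^2$ norm at most $Ce$. Therefore periodicity and \eqref{eq:hess} give
\begin{equation}\label{eq:layer}
|L(u\circ S)-(Lu)\circ S|\le CMe\,d^{\alpha-1}\mathbf 1_{\{d<d_0\}}.
\end{equation}
Since $S$ maps $\partial\cD$ into itself and $\ep t\le Ce$, (A2) gives
\begin{equation}\label{eq:bderr}
|B(\ep y,y,D(u\circ S))|\le CMe\quad\text{on }\partial\cD.
\end{equation}

Let $w$ solve $Lw=(Lu)\circ S-Lu$ in $\cD\cap B_{4JR}$, with boundary values $u\circ S-u$. These values are $C^{1,\alpha}$, so $w$ is $C^1$ up to $\partial\cD\cap B_{4JR}$. Define $\Psi$ by $\Psi(0)=0$ and $\Psi'(a)=\int_a^\infty s^{\alpha-1}\exp(-s)\,ds$. It is bounded and Lipschitz. With $W$ from Lemma \ref{lem:W},
\[
L\Psi(W)=-\Psi''(W)\,ADW\cdot DW\ge c\,d^{\alpha-1}\mathbf 1_{\{d<d_0\}}.
\]
By \eqref{eq:layer} and the maximum principle,
\[
|w-(u\circ S-u)|\le CMe\,\Psi(W)\le CMe\min\{1,d\}.
\]
In particular, the gradient of this difference is at most $CMe$ on $\partial\cD$. Together with \eqref{eq:obl} and \eqref{eq:bderr}, this yields
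\begin{equation}\label{eq:w}
|Lw|\le2/R\ \text{ in }\cD,\qquad |\partial_\nu w|\le\Lambda^2|\Pi_\nu Dw|+CMe\ \text{ on }\partial\cD.
\end{equation}

Let $y\in\ol\cD$ with $|y|\le s(t)$, and put $\kappa:=\min\{K_t,(R/t)^{1/4}\}$. By \eqref{eq:room}, all points within the distance $C\kappa t$ of $y$ lie in $B_{s(2t)}$ if $J$ is large. We have $|S-X_{z'}|\le Ce$ and $|X_{z'}-X_v|\le2\ell_t$. Applying Proposition \ref{prop:hol} to $u$, we get, in $B_{2\kappa t}(y)$,
\[
|w-(u\circ X_v-u)|\le CMe+C(\ell_t/t)^\alpha t\,m(2t),\qquad |w|\le CMe+Ct\,m(2t).
\]
Applying it to $w$, by means of \eqref{eq:w}, we get
\[
|w(X_vy)-w(y)|\le C\kappa^{-\alpha}\big(t\,m(2t)+\kappa tMe+\kappa^2t^2/R\big).
\]
Consequently,
\[
|u(X_{2v}y)-2u(X_vy)+u(y)|\le t\big(a_t\,m(2t)+b_tM\big),
\]
where
\[
a_t:=C\big(\kappa^{-\alpha}+(\ell_t/t)^\alpha+(t/R)^{1/2}\big),\qquad b_t:=Ce\kappa^{1-\alpha}.
\]
Since $|u(X_{2v}y)-u(y)|\le2t\,\tau(2t)$, the inequality of the lemma follows. The bounds for the sums follow from \eqref{eq:sums} and the definition of $\kappa$.
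\end{proof}

\begin{proof}[Proof of Proposition {\rm\ref{prop:int}}]
By Lemmas \ref{lem:normal} and \ref{lem:tan},
\[
\mu(t)\le(1+Ca_t)\mu(2t)+b_tM\quad\text{for }t\notin\cE.
\]
By Lemma \ref{lem:normal}, inequality \eqref{eq:cross} also holds for $\mu$. We descend from $t=R$ to $t=1$, using \eqref{eq:cross} once for each component of $\cE$. Since $\prod(1+Ca_t)\le C$, we obtain
\[
m(1)\le C\mu(1)\le CN^{1-\alpha}\big(m_0+(N^{-1+\alpha/2}+\eta)M\big).
\]
Finally, $|Du(x_0)|\le Cm(1)$, by (K1) if $\dist(x_0,\partial\Omega)\le2\ep$ and by (K2) otherwise. For $\eta\le1/N$ the resulting coefficient of $M$ is at most $CN^{-\alpha/2}$. This is less than $1/4$ for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:main}}]
For $Q\ge1$, the operator $B(x,y,Qp)/Q$ satisfies (A2) and (A3) with the same $\Lambda$. Dividing $u$ by a constant, we may thus assume $r(\|f\|_\infty+\ep\|Df\|_\infty)\le1$. Let $x_1$ maximize $\rho(x)|Du(x)|$ over $\ol\Omega\cap\ol B_{\eta r}(x_0)$, where $\rho(x):=\eta r-|x-x_0|$. We may assume that the maximum is positive. Then $|Du|\le2|Du(x_1)|$ in $B_{\rho(x_1)/2}(x_1)$. Proposition \ref{prop:int} in this ball gives
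\[
|Du(x_1)|\le\frac12|Du(x_1)|+C\Big(1+\rho(x_1)^{-1}\osc_{B_r(x_0)}u\Big).
\]
Hence $\eta r|Du(x_0)|\le\rho(x_1)|Du(x_1)|\le C(r+\osc_{B_r(x_0)}u)$.
\end{proof}

\section{Proof of Theorem \ref{thm:glob}}\label{sec:glob}

By Lemma \ref{lem:sup}, $\|u^\ep\|_\infty\le C$. By (K1), $\|Du^\ep\|_\infty\le C/\ep+C\ep^2\|Du^\ep\|_\infty$. Therefore $|L_\ep u^\ep|+\ep|D(L_\ep u^\ep)|\le C$. We can now use Theorem \ref{thm:main} with $r=\sqrt\ep$ where $\dist(x,\partial\Omega)\le\sqrt\ep$, and (K2) elsewhere. This reduces \eqref{eq:glob} to the bound
\begin{equation}\label{eq:osc}
\osc_{B_r(x)}u^\ep\le Cr^\sigma\quad\text{for }r\ge\sqrt\ep
\end{equation}
at the relevant boundary points $x$. Proposition \ref{prop:hol} gives \eqref{eq:osc} for $\sigma=\alpha$, which proves (i). For (ii) and (iii) we use the compactness method of \cite{AL}.

\subsection{Limits of boundary conditions}

Let $R_j\to\infty$ and $y_j\in\partial\cD_j$, and assume that the domains $(\cD_j-y_j)/R_j$ converge locally in $C^2$ to $\Omega_\infty$. Let $\gamma_j\cdot Du_j=g_j$ on $\partial\cD_j$, where $|\gamma_j|\le C$ and $\gamma_j\cdot\nu\ge0$. Assume that, locally uniformly in the region considered,
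\[
R_j^{-1}u_j(y_j+R_j\,\cdot)\to v,\qquad R_j(Lu_j)(y_j+R_j\,\cdot)\to F.
\]

\begin{defn}\label{def:eff}
A pair $(\bar\gamma,\bar g)\in\R^n\times\R$ is effective at $\xi\in\partial\Omega_\infty$ if the following holds for each $p\in\R^n$ and each sequence $\hat y_j\in\partial\cD_j$ with $(\hat y_j-y_j)/R_j\to\xi$. There are $T_j\to\infty$ with $T_j=o(R_j)$, numbers $\lambda_j\ge c$, and solutions of $LU_j=0$ in $\cD_j\cap B_{T_j}(\hat y_j)$ such that $\osc(U_j-p\cdot y)=o(T_j)$ and
\[
\gamma_j\cdot DU_j-g_j=\lambda_j(\bar\gamma\cdot p-\bar g)+o(1)\quad\text{on }\partial\cD_j\cap B_{T_j}(\hat y_j).
\]
\end{defn}

The next lemma is a form of the perturbed test function method \cite{E}.

\begin{lem}\label{lem:limit}
We have $L_0v=F$ in $\Omega_\infty$. If $(\bar\gamma,\bar g)$ is effective at $\xi$, then $\bar\gamma\cdot Dv=\bar g$ at $\xi$ in the viscosity sense.
\end{lem}

\begin{proof}
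Let $v-\varphi$ have a strict local maximum at $\xi\in\ol\Omega_\infty$, where $\varphi$ is smooth and $L_0\varphi(\xi)>F(\xi)$. Put $\varphi_j:=R_j\varphi((\cdot-y_j)/R_j)$. Then $u_j-E_1\varphi_j$ attains its maximum over the corresponding neighborhood at points $\hat y_j$ with $(\hat y_j-y_j)/R_j\to\xi$. By \eqref{eq:exp} these are boundary points for large $j$, so $\xi\in\partial\Omega_\infty$.

Let $p:=D\varphi(\xi)$. In $B_{T_j}(\hat y_j)$ we have $u_j-u_j(\hat y_j)\le p\cdot(y-\hat y_j)+o(T_j)$ and $Lu_j=o(1/T_j)$. Lemma \ref{lem:contact}, applied to $u_j-U_j$ with $\lambda=o(1)$, gives a boundary point at which $\gamma_j\cdot D(u_j-U_j)\ge-o(1)$. Hence $\bar\gamma\cdot p\le\bar g$. Minima are treated in the same way.
\end{proof}

We shall use \cite[Theorems 1.2 and 1.3]{LZ}. If $F$ is H\"older continuous, a viscosity solution of such a linear oblique problem is locally $C^{1,\beta}$ up to the boundary for some $\beta>0$, with the usual estimate, where $\bar\gamma,\bar g$ are H\"older continuous. It is $C^{2,\beta}$ where they are smooth.

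\subsection{Approximate correctors}

Let $B=B_{\rm N}$. Fix $x\in\partial\Omega$, and write $\nu=\nu(x)$, $\gamma=\gamma(x,\cdot)$ and $H_s:=\{y\cdot\nu<s\}$. As in the ergodic problems of \cite{BDLS}, we consider, for small $\delta>0$,
\begin{equation}\label{eq:cell}
Lw=0\ \text{ in }H_s,\qquad \delta w+\gamma\cdot(DP_p+Dw)=0\ \text{ on }\partial H_s.
\end{equation}

\begin{lem}\label{lem:cell}
Problem \eqref{eq:cell} has a unique bounded solution $w_{\delta,s}$, which is linear in $p$. For $p=\nu$ we have $-\delta w_{\delta,s}\ge c$. For $|p|=1$ and $s\le s'\le s+1$,
\begin{equation}\label{eq:cellb}
\delta|w_{\delta,s}|+\|Dw_{\delta,s}\|_{C^\alpha}\le C,\qquad \delta|w_{\delta,s}-w_{\delta,s'}|\le C|s-s'|^\alpha\quad\text{in }H_s.
\end{equation}
Let $N$ be large and $\delta=\omega_N(\nu)/N>0$. Define $\bar\gamma(x,N)$ by $\bar\gamma(x,N)\cdot p:=-\delta w_{\delta,0}(0)$. Then, for all $s$,
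\begin{equation}\label{eq:cellerr}
|\gamma\cdot(DP_p+Dw_{\delta,s})-\bar\gamma(x,N)\cdot p|\le CN^{-\alpha}|p|\quad\text{on }\partial H_s.
\end{equation}
\end{lem}

\begin{proof}
Let $|p|=1$. Exhaust $H_s$ by smooth bounded domains, and interpolate the boundary condition with $\delta w+\partial_\nu w=0$ near the edge of the flat part. The maximum principle gives $\delta|w|\le C$, and local estimates allow us to pass to the limit. By the same estimates, the gradient of a bounded solution is bounded and uniformly continuous.

We have the following comparison principle. If $w$ is bounded, $Dw$ is uniformly continuous, $Lw=0$, and $\delta w+\gamma\cdot Dw\le b$ on $\partial H_s$, then $\delta w\le b$. Indeed, $\sup_{H_s}w=\sup_{\partial H_s}w$ by the Phragm\'en--Lindel\"of principle. Along a maximizing sequence on $\partial H_s$, we have $\Pi_\nu Dw\to0$ and $\liminf\partial_\nu w\ge0$, which proves the claim. Uniqueness and linearity follow.

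Letting $R\to\infty$ in Lemma \ref{lem:W}, we get $W$ on $H_s$. The function $w^*:=s-W-P_\nu$ is bounded by $C$, and $\gamma\cdot(DP_\nu+Dw^*)\ge c$ on $\partial H_s$. For $p=\nu$, comparison gives $\delta w_{\delta,s}\le C\delta-c$.

Let $M:=\sup|Dw_{\delta,s}|$ and $a\in(0,1)$. Apply Theorem \ref{thm:main} to $(P_p+w_{\delta,s})/(1+aM)$ on balls of radius $a/\delta$, rescaled to radius one. The term $\delta w_{\delta,s}/(1+aM)$ is then a bounded function of the slow variable, with Lipschitz constant at most one. Thus $M\le C(1+aM+1/a)$, and a small $a$ gives $M\le C$. The first bound in \eqref{eq:cellb} now follows from (K1). It shows that $w_{\delta,s'}$ satisfies the boundary condition on $\partial H_s$ up to $C|s-s'|^\alpha$, and comparison gives the second bound.

Finally, let $y\in\partial H_s$. By Lemma \ref{lem:lat} (i), there is $z\in\Z^n$ with $|y-z|\le C/\omega_N$ and $|s-z\cdot\nu|\le C/N$. Since $w_{\delta,s}(\cdot+z)=w_{\delta,s-z\cdot\nu}$, \eqref{eq:cellb} gives
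\[
\delta|w_{\delta,s}(y)-w_{\delta,0}(0)|\le CN^{-\alpha}+C\delta/\omega_N\le CN^{-\alpha}.
\]
This is \eqref{eq:cellerr}.
\end{proof}

In the plane, the direction of $\bar\gamma$ does not jump at a rational normal.

\begin{lem}\label{lem:plane}
Let $n=2$ and $\nu_*:=\nu(x_*)=k/|k|$, where $k\in\Z^2$ is primitive. There are $p_*\ne0$ and $C_k$ with the following property. If $x_j\to x_*$ and $t_j:=|\Pi_{\nu(x_j)}k|>0$, then $\limsup_j|\bar\gamma(x_j,N)\cdot p_*|\le C_k/N$ for each large $N$.
\end{lem}

\begin{proof}
Consider first \eqref{eq:cell} at $x_*$, and put $\gamma_\delta(s)\cdot p:=-\delta w_{\delta,s}(s\nu_*)$. The functions $\gamma_\delta$ are $|k|$-periodic and bounded in $C^\alpha$, and $\gamma_\delta\cdot\nu_*\ge c$. Fix a sequence $\delta\to0$ along which $\gamma_\delta\to\gamma_0$ uniformly. Since $w_{\delta,s}$ is periodic along $\partial H_s$ and uniformly Lipschitz, along this sequence
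\begin{equation}\label{eq:rat}
\gamma\cdot(DP_p+Dw_{\delta,s})=\gamma_0(s)\cdot p+o(1)\quad\text{on }\partial H_s,\ \text{ uniformly in }s.
\end{equation}

Let $e$ be either unit vector orthogonal to $k$, and put $\Gamma(\xi):=\gamma_0(\xi\cdot e/|k|)$. We claim that there are $p_*\ne0$, independent of the choice of $e$, and a bounded periodic $w_*\in C^{1,\alpha}(\ol H_0)$ with
\[
L_0w_*=0\ \text{ in }H_0,\qquad \Gamma\cdot(p_*+Dw_*)=0\ \text{ on }\partial H_0.
\]
After a linear change of variables we may assume $L_0=-\Delta$. Identify $\R^2$ with $\mathbb C$. Let $\Theta$ be the bounded holomorphic function with $\re\Theta=\arg\Gamma$ on $\partial H_0$ and $\im\Theta\to0$ at infinity. Define $v_*$ by $\partial_1v_*-i\partial_2v_*=i\exp(-i\Theta)$, so that $\Gamma\cdot Dv_*=0$. As the depth grows, $\Theta$ tends exponentially to the mean of $\arg\gamma_0$, which does not depend on $e$. Thus $v_*=p_*\cdot\xi+w_*$ is as claimed.

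For large $j$ we have $\omega_N(\nu(x_j))=t_j$. Let $w_j$ solve \eqref{eq:cell} at $x_j$ with $p=p_*$, $s=0$ and $\delta=t_j/N$. Along a subsequence, $\Pi_{\nu(x_j)}k/t_j\to e$, and $t_jw_j(\cdot/t_j)$ converges to a bounded Lipschitz function $w$. We apply Lemma \ref{lem:limit} to $P_{p_*}+w_j$, with $y_j=0$ and $R_j=1/t_j$.

If $\hat y_j$ are boundary points with $t_j\hat y_j\to\xi$, then $\hat y_j\cdot\nu_*\to\xi\cdot e/|k|$. In the ball of radius $T_j:=t_j^{-1/2}$ about $\hat y_j$, the boundary lies within $o(1)$ of a line with normal $\nu_*$. The functions in \eqref{eq:rat}, with $\delta\to0$ slowly, therefore show that $(\Gamma(\xi),-w(\xi)/N)$ is effective at $\xi$. Hence
\[
L_0w=0\ \text{ in }H_0,\qquad w/N+\Gamma\cdot(p_*+Dw)=0\ \text{ on }\partial H_0.
\]
By \cite{LZ} and comparison with $w_*$, we get $|w|\le2\|w_*\|_\infty$. Since $\bar\gamma(x_j,N)\cdot p_*\to-w(0)/N$, the lemma follows.
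\end{proof}

\subsection{Decay of the oscillation}

\begin{proof}[Proof of Theorem {\rm\ref{thm:glob} (ii), (iii)}]
The vectors of Lemma \ref{lem:cell} satisfy $|\bar\gamma|\le C$ and $\bar\gamma\cdot\nu\ge c$. For a constant vector of this kind, solutions of $L_0v=0$ in a unit half-ball with $\bar\gamma\cdot Dv=0$ on the flat part satisfy $|Dv|\le C_*\osc v$ in $B_{1/2}$. Fix $\lambda\in(0,\frac12)$ with $4C_*\lambda\le\lambda^\sigma$, and put $Q(x,r):=\max\{\osc_{B_r(x)}u^\ep,r^\sigma\}$. By iteration, \eqref{eq:osc} follows if
\begin{equation}\label{eq:decay}
\osc_{B_{\lambda r}(x)}u^\ep\le\lambda^\sigma Q(x,r)
\end{equation}
whenever $r$ and $\sqrt\ep/r$ are small enough.

Call a sequence $(\ep_j,x_j,r_j)$ \emph{bad} if it violates \eqref{eq:decay}, with $x_j\to x_*$ in $\partial\Omega$, $r_j\to0$ and $\sqrt{\ep_j}/r_j\to0$. By Proposition \ref{prop:hol}, along a subsequence,
\[
\frac{u^{\ep_j}(x_j+r_j\,\cdot)-u^{\ep_j}(x_j)}{Q(x_j,r_j)}\to v
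\]
locally uniformly in a unit half-ball, with $\osc v\le1$ and $\osc_{B_\lambda}v\ge\lambda^\sigma$. This is the setting of Lemma \ref{lem:limit}, with $R_j=r_j/\ep_j$, $F=0$ and $g_j\to0$. By the choice of $\lambda$, the function $v$ cannot satisfy $\bar\gamma\cdot Dv=0$ for a constant vector $\bar\gamma$ as above.

We claim that no bad sequence admits numbers $N_j\to\infty$ with
\begin{equation}\label{eq:nores}
r_jT_j\to0,\quad\text{where }T_j:=N_j^2/\omega_{N_j}(\nu(x_j)).
\end{equation}
Indeed, in $B_{T_j}(\hat y_j)$ the boundary lies within $Cr_jT_j=o(1)$ of a hyperplane with normal $\nu(x_j)$. Let $U_j:=P_p+w_{\delta,s}$ be given by Lemma \ref{lem:cell} for $x_j$ and $N_j$, where $H_s$ is the smallest half-space with this normal that contains $\cD_j\cap B_{T_j}(\hat y_j)$. By \eqref{eq:cellb} and \eqref{eq:cellerr}, along a subsequence the pair $(\lim\bar\gamma(x_j,N_j),0)$ is effective at every $\xi$. This is a contradiction.

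We prove (ii). It suffices to find $N$ such that, for each $t>0$, \eqref{eq:decay} holds whenever $\omega_N(\nu(x))\ge t$ and $r$, $\sqrt\ep/r$ are small in terms of $t$. If this failed for every $N=j$, we could choose a bad sequence satisfying \eqref{eq:nores} with $N_j=j$.

For (iii), we show that there is no bad sequence at all. If $\nu(x_*)$ is not parallel to an integer vector, then \eqref{eq:nores} holds when $N_j\to\infty$ slowly. So let $\nu(x_*)=k/|k|$ with $k$ primitive. We may assume $(x_*-x_j)/r_j\to\xi_*\in\R^2\cup\{\infty\}$.

Let $\xi\ne\xi_*$, let $\hat y_j$ be as in Definition \ref{def:eff}, and put $\hat x_j:=\ep_j\hat y_j$. Since the curvature does not vanish, $t_j:=|\Pi_{\nu(\hat x_j)}k|\ge c_\xi r_j$. By Lemma \ref{lem:plane}, we can let $N_j\to\infty$ so slowly that
\[
\omega_{N_j}(\nu(\hat x_j))=t_j,\qquad \bar\gamma(\hat x_j,N_j)\cdot p_*\to0,\qquad T_j:=N_j^2/t_j=o(\ep_j^{-1/2}).
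\]
Then $\bar\gamma(\hat x_j,N_j)=\lambda_j\bar\gamma+o(1)$, where $\lambda_j\ge c$ and $\bar\gamma$ is the unit vector with $\bar\gamma\cdot p_*=0$ and $\bar\gamma\cdot k>0$. In $B_{T_j}(\hat y_j)$ the boundary lies within $C\ep_jT_j^2=o(1)$ of its tangent line. By Lemma \ref{lem:cell} at $\hat x_j$, the pair $(\bar\gamma,0)$ is effective at $\xi$.

Thus the harmonic function $\bar\gamma\cdot Dv$ (in coordinates where $L_0=-\Delta$) vanishes on the boundary except possibly at $\xi_*$. Since $v\in C^\alpha$, the scaled gradient estimate shows that it is $O(|\xi-\xi_*|^{\alpha-1})$. By odd reflection the singularity is removable. Its harmonic conjugate is then smooth as well, so $v$ satisfies $\bar\gamma\cdot Dv=0$ classically. This is again a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

\subsection{An explicit cell problem}

Let $A=I$, $k\in\Z^n\setminus\{0\}$ and $\vartheta:=2\pi k\cdot y$. Consider
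\begin{equation}\label{eq:model}
\gamma=\nu+b_0+b_1\cos\vartheta,\qquad g=g_0+g_1\sin\vartheta,
\end{equation}
where $b_0,b_1$ are smooth tangent fields on $\partial\Omega$ and $g_0,g_1\in\R$. At a point $x$ with $\omega:=|\Pi_\nu k|>0$, put $\eta:=\Pi_\nu k/\omega$ and $\beta_i:=b_i\cdot\eta$. The equation
\begin{equation}\label{eq:a}
\beta_1(1+a^2)=2a(\beta_0-i)
\end{equation}
has no root on the unit circle, and for $\beta_1\ne0$ the product of its roots is one. So it has exactly one root $a$ with $|a|<1$. This root is smooth in $(\beta_0,\beta_1)$, and $|a|\le1-c$. Define
\begin{equation}\label{eq:eff}
\bar\gamma(x):=\nu+b_0-(\re a)b_1,\qquad \bar g(x):=g_0-g_1\im a.
\end{equation}

\begin{lem}\label{lem:expl}
Freeze the data at such a point $x$. For $p\in\R^n$ and $s\in\R$, there is a harmonic function $w$ in $\{y\cdot\nu<s+c/\omega\}$ such that $|D^iw|\le C(1+|p|)\omega^{i-1}$ for $i=0,1,2$, and
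\[
\gamma\cdot(p+Dw)-g=\bar\gamma\cdot p-\bar g\quad\text{on }\{y\cdot\nu=s\}.
\]
\end{lem}

\begin{proof}
Let $Z:=y\cdot\eta+i(s-y\cdot\nu)$ and $\zeta:=\exp(2\pi i(\omega Z+s\,k\cdot\nu))$. On the hyperplane we have $\zeta=e^{i\vartheta}$, and by \eqref{eq:a},
\[
1+i(\beta_0+\beta_1\cos\vartheta)=a_0(1+a\zeta)(1+a/\zeta),\qquad a_0:=\frac{1+i\beta_0}{1+a^2}.
\]
Put $b:=b_1\cdot p+ig_1$ and
\[
\mathcal F(Z):=\frac{-ib\zeta}{a_0(1+a\zeta)}.
\]
Let $w$ be the real part of the primitive of $\mathcal F$ which vanishes as $\im Z\to\infty$. The bounds for $w$ are clear. We have $\partial_\eta w=\re\mathcal F$ and $\partial_\nu w=\im\mathcal F$, so on the hyperplane
\[
\gamma\cdot Dw=\im\big[(1+i(\beta_0+\beta_1\cos\vartheta))\mathcal F\big]=-\re[b(\zeta+a)].
\]
Adding $\gamma\cdot p-g=(\nu+b_0)\cdot p-g_0+\re(b\zeta)$ gives the assertion.
\end{proof}

We use this lemma as follows. In Definition \ref{def:eff}, let $\cD_j=\Omega/\ep_j$, $R_j\ge\ep_j^{-1/2}$ and $\hat x_j:=\ep_j\hat y_j$. Suppose that $\omega(\hat x_j)/\sqrt{\ep_j}\to\infty$. Choose $T_j$ with $T_j\omega(\hat x_j)\to\infty$ and $\ep_jT_j^2\to0$. In $B_{T_j}(\hat y_j)$, the boundary lies within $o(1)$ of its tangent plane. Hence the functions
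\begin{equation}\label{eq:U}
U_j:=p\cdot y+w
\end{equation}
meet the requirements of Definition \ref{def:eff} for the pair $\lim(\bar\gamma,\bar g)(\hat x_j)$, whenever this limit exists.

\subsection{Failure above the scale $\sqrt\ep$}

\begin{proof}[Proof of Theorem {\rm\ref{thm:sharp} (i)}]
Near a boundary point farthest from the origin, the Gauss map is a local diffeomorphism. So there is $x_*\in\partial\Omega$ with $\nu_*:=\nu(x_*)=k/|k|$ for some $k\in\Z^n$, at which the symmetric map $Q:=D\nu(x_*)$ of $\nu_*^\perp$ is invertible. Fix a unit vector $e\perp\nu_*$ and a small $\lambda>0$.

In case (a), take
\[
\gamma:=\frac{\nu+\lambda\cos\vartheta\,\Pi_\nu e}{1+\lambda\sin\vartheta}.
\]
The condition $\gamma\cdot Du=1$ is equivalent to the one given by \eqref{eq:model} with $b_0=0$, $b_1=\lambda\Pi_\nu e$, $g_0=1$ and $g_1=\lambda$. Here $a=i\psi(\beta_1)$, where $\psi(\beta):=\beta/(1+\sqrt{1+\beta^2})$. Therefore
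\begin{equation}\label{eq:jump}
\bar\gamma=\nu,\qquad \bar g=1-\lambda\psi(\lambda e\cdot\eta).
\end{equation}

Lemma \ref{lem:sup} gives $\|u^\ep\|_\infty\le Cr_\ep$. Suppose that $\|Du^\ep\|_\infty\le C$ along a sequence $\ep\to0$. Put $\rho:=(r_\ep\sqrt\ep)^{1/2}$. A subsequence of $(u^\ep(x_*+\rho\,\cdot)-u^\ep(x_*))/\rho$ converges to a Lipschitz function $v$ on $H:=\{\xi\cdot\nu_*<0\}$ with $v(0)=0$. It is harmonic, since $\rho|L_\ep u^\ep|\le C\rho/r_\ep\to0$.

At boundary points $x_*+\rho\xi+o(\rho)$ with $\xi\ne0$, we have $\Pi_\nu k=-\rho|k|Q\xi+o(\rho)$. Since $\rho/\sqrt\ep\to\infty$, Lemma \ref{lem:limit} with \eqref{eq:U}, and \cite{LZ}, give
\begin{equation}\label{eq:neu}
\partial_{\nu_*}v=1+\lambda\psi\Big(\lambda\frac{l(\xi)}{|Q\xi|}\Big)\quad\text{on }\partial H\setminus\{0\},\qquad l(\xi):=Qe\cdot\xi.
\end{equation}
The function $G:=l(\xi)|\xi|^{-n}$ is harmonic away from $0$, and its normal derivative vanishes on $\partial H$. Apply Green's identity to $v$ and $G$ in $H\cap\{1<|\xi|<R\}$. Since $v$ is Lipschitz, the integrals over the two half-spheres are bounded in $R$. By \eqref{eq:neu}, the integral over the flat part is
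\[
\lambda\log R\int_{\partial H\cap\partial B_1}\psi\Big(\lambda\frac{l(\xi)}{|Q\xi|}\Big)l(\xi)\,d\mathcal H^{n-2}.
\]
The last integral is positive, and we reach a contradiction as $R\to\infty$.

In case (b), put
\[
c_\lambda:=\sqrt{1-\lambda^2},\qquad V(\vartheta):=c_\lambda\frac{\nu_*+\lambda\cos\vartheta\,e}{1+\lambda\sin\vartheta}.
\]
The mean of $V$ is $\nu_*$. So there is a diffeomorphism $\Phi$ of $\R^n$, with $\Phi(y)-y$ periodic, such that $D\Phi=I+(V-\nu_*)\otimes\nu_*$. Let
\[
A:=(\det D\Phi)(D\Phi)^{-1}(D\Phi)^{-T}.
\]
Then $L(U\circ\Phi)=0$ for every harmonic $U$. In particular $DP_p=(D\Phi)^Tp$, so $\ol A$ is the mean of the adjugate of $D\Phi$, which is $I$.

The function $c_\lambda u^\ep$ satisfies $\tilde\gamma\cdot D(c_\lambda u^\ep)=1+\lambda\sin\vartheta$, where $\tilde\gamma:=c_\lambda^{-1}(1+\lambda\sin\vartheta)\nu$. We repeat the argument above with $U_j\circ\Phi$ in place of $U_j$. Since $\omega(\hat x_j)\to0$, this function is well defined, and $|D^2U_j|\to0$. Since also $\nu\to\nu_*$,
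\[
\tilde\gamma\cdot D(U_j\circ\Phi)=(\nu+\lambda\cos\vartheta\,\Pi_\nu e)\cdot DU_j+o(1).
\]
We obtain \eqref{eq:neu} again, and the same contradiction.
\end{proof}

\begin{rem}
By \eqref{eq:jump}, the effective condition for the Laplacian can have different limits as $\nu$ approaches $k/|k|$ from different sides. Hence the continuity in the normal asserted in \cite[Theorem 1.2 (b)]{CK2} (we refer to the arXiv version) does not hold in general when a tangential coefficient oscillates. The case $\gamma=\nu$ treated in \cite{CK1} is not affected.
\end{rem}

\subsection{Optimality of the exponent $1/2$}

We recall a consequence of Kondrat'ev's theory (\cite{Ko}, \cite[Chapters 5 and 6]{KMR}). Let $H$ be a half-space with $0\in\partial H$, and let $\gamma_*$ be a smooth oblique field on $\partial H\setminus\{0\}$ which is homogeneous of degree zero. The operator pencil of the problem
\begin{equation}\label{eq:cone}
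\Delta v=0\ \text{ in }H,\qquad \gamma_*\cdot Dv=0\ \text{ on }\partial H\setminus\{0\}
\end{equation}
has finitely many eigenvalues with real part in any bounded interval. If $\mu$ is not the real part of an eigenvalue, then the only solution with $|v(\xi)|\le C|\xi|^\mu$ in $H$ is zero.

\begin{proof}[Proof of Theorem {\rm\ref{thm:sharp} (ii)}]
Let $\sigma:=\delta/2$, and set
\[
\Omega:=\Big\{\Big(\sqrt{x_2^2+x_3^2}-2\Big)^2+x_1^2<1\Big\},\qquad
\gamma:=\nu-\kappa\Pi_\nu e_2-2\kappa\cos(2\pi y_3)\Pi_\nu e_1,
\]
where $\kappa$ will be large. This is \eqref{eq:model} with $k=e_3$ and $g=0$. The field $\bar\gamma$ in \eqref{eq:eff} is smooth outside $\Sigma:=\{\pm e_3,\pm3e_3\}$. Under the reflection $x_1\mapsto-x_1$, the number $\beta_0$ is unchanged, while $\beta_1$ and $a$ change sign. The field $b_0$ is mapped to itself, and $b_1$ to $-b_1$. Hence $\bar\gamma$ is invariant under this reflection.

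\emph{Step 1.} By Theorem \ref{thm:glob} (i), every sequence $\ep\to0$ has a subsequence along which $u^\ep$ converges uniformly to a H\"older continuous function $u$. By Lemma \ref{lem:limit} with $R_j=1/\ep_j$, \eqref{eq:U} and \cite{LZ},
\[
u-\Delta u=x_1\ \text{ in }\Omega,\qquad \bar\gamma\cdot Du=0\ \text{ on }\partial\Omega\setminus\Sigma
\]
in the classical sense. The odd part $u_o(x):=\frac12(u(x)-u(-x_1,x_2,x_3))$ solves the same problem. It vanishes on $\{x_1=0\}$, which contains $\Sigma$. The strong maximum principle and the Hopf lemma give $u_o>0$ on $\ol\Omega\cap\{x_1>0\}$.

\emph{Step 2.} We bound $u_o$ from below near $x_*:=e_3$. There $\Omega=\{d>0\}$, where
\[
d:=x_3-h(x_1,x_2),\qquad h=1+\tfrac12(x_1^2-x_2^2)+O(|(x_1,x_2)|^4).
\]
Consequently $\eta=(x_1,-x_2,0)/|(x_1,x_2)|+o(1)$ as $x\to x_*$. Put
\[
X:=x_1+x_2,\qquad t:=\frac{x_1-x_2}X,\qquad q:=t^2+\frac dX,
\]
and let $\mathcal C:=\{0<X\le r_0,\ d\ge0,\ q\le1/25\}$. In $\mathcal C$ we have $2/3\le x_2/x_1\le3/2$.

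By \eqref{eq:a}, $\frac12(a+1/a)=\eta_2/(2\eta_1)+i/(2\kappa\eta_1)$. On $\mathcal C\cap\partial\Omega$ this number lies within $O(1/\kappa)+o(1)$ of $-x_2/(2x_1)\in[-\frac34,-\frac13]$. Hence $\re a=-x_2/(2x_1)+O(1/\kappa)+o(1)$. If $r_0$ is small in terms of $\kappa$, then
\begin{equation}\label{eq:drift}
|\bar\gamma+\kappa Y|\le C\quad\text{on }\mathcal C\cap\partial\Omega,\qquad Y:=(x_2/x_1,1,0),
\end{equation}
with $C$ independent of $\kappa$.

Let $\varphi:=X^\sigma(e^{-mq}-e^{-m/25})$. In $\mathcal C$ we have $1\le X|Dq|\le C$ and $X^2|D^2q|\le C$. So, for a large absolute constant $m$,
\[
\Delta\varphi\ge X^{\sigma-2}e^{-mq}(m^2-Cm-C)>\varphi.
\]
Next, $Y\cdot DX=X/x_1$, $Y\cdot Dt=-2t/x_1$ and $Y\cdot Dd=O(X)$. On $\mathcal C\cap\partial\Omega$ this gives, for small $r_0$,
\[
Y\cdot D\varphi=\frac{X^\sigma}{x_1}\Big(\sigma\big(e^{-mt^2}-e^{-m/25}\big)+4mt^2e^{-mt^2}\Big)+O(X^\sigma)\ge c_\sigma X^{\sigma-1}.
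\]
Since $|D\varphi|\le CX^{\sigma-1}$, \eqref{eq:drift} allows us to fix $\kappa$, and then $r_0$, so that $\bar\gamma\cdot D\varphi<0$ there.

Choose $c>0$ with $u_o\ge c\varphi$ on $\mathcal C\cap\{X=r_0\}$. The function $\varphi$ vanishes at $x_*$ and on $\{q=1/25\}$. The maximum principle therefore gives $u_o\ge c\varphi$ in $\mathcal C$. On the curve $t=d=0$, this yields
\begin{equation}\label{eq:slow}
\max_{\partial\Omega\cap\ol B_r(x_*)}|u-u(x_*)|\ge cr^\sigma\quad\text{for small }r.
\end{equation}
Thus no limit $u$ belongs to $C^\delta(\partial\Omega)$, and so $\|u^\ep\|_{C^\delta(\partial\Omega)}\to\infty$.

\emph{Step 3.} As $x\to x_*$ along $\partial\Omega$ in the direction $\xi$, the vector $\bar\gamma(x)$ tends to $\gamma_*(\xi)$, where $\gamma_*$ is smooth, oblique and homogeneous of degree zero. Choose $\mu\in(\sigma,\delta)$ which is not the real part of an eigenvalue of \eqref{eq:cone}.

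Suppose that $\|Du^\ep\|_\infty<\ep^{-1/2+\delta}$ along a sequence $\ep\to0$. We may assume $u^\ep\to u$ as in Step 1. Put
\[
M_\ep(r):=\max_{\ol\Omega\cap\ol B_r(x_*)}|u^\ep-u^\ep(x_*)|,
\]
and let $\rho=\rho_\ep$ maximize $r^{-\mu}M_\ep(r)$ over $r>0$. By \eqref{eq:slow}, the maximum tends to infinity. Hence $\rho\to0$. Moreover,
\[
\rho^{-\mu}M_\ep(\rho)\le C\rho^{1-\mu}\ep^{-1/2+\delta}=C(\rho/\sqrt\ep)^{1-\mu}\ep^{\delta-\mu/2},
\]
so $\rho/\sqrt\ep\to\infty$. The functions
\[
v_\ep:=\frac{u^\ep(x_*+\rho\,\cdot)-u^\ep(x_*)}{M_\ep(\rho)}
\]
satisfy $|v_\ep(\xi)|\le|\xi|^\mu$, $\max_{\ol B_1}|v_\ep|=1$ and $\Delta v_\ep\to0$. By Proposition \ref{prop:hol}, a subsequence converges locally uniformly to some $v\not\equiv0$ with $|v(\xi)|\le|\xi|^\mu$. By Lemma \ref{lem:limit}, \eqref{eq:U} and \cite{LZ}, $v$ solves \eqref{eq:cone}. This contradicts the choice of $\mu$.
\end{proof}

\end{document}
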